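# Separating Computational and Statistical Differential Privacy from Indistinguishability Obfuscation and One-Way Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can a single curator solve a task with computational differential privacy that is impossible with statistical differential privacy? The only known positive answer assumes differing-inputs obfuscation and laconic keyless collision-resistant hashing. We give a positive answer from subexponentially secure indistinguishability obfuscation and one-way functions, and hence from well-founded assumptions. The gap we obtain is essentially the largest possible. On databases of $n$ rows, our task is solved with probability 1 under computational privacy, for every $\varepsilon=\omega(\log n/n)$. Every statistically $(\varepsilon',\delta)$-private mechanism solves it with probability at most $n\delta+2^{-n}$, even when $\varepsilon'$ is an arbitrarily large prescribed polynomial.

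## 1. Introduction

### 1.1 The problem

A database is a list of rows. Two databases are *neighbors* if they differ by adding, removing or replacing one row. A mechanism $M$ is *$(\varepsilon,\delta)$-statistically differentially private* (SDP) if, for all neighbors $D,D'$ and all tests $A$,
$$\Pr[A(M(D))=1]\le e^{\varepsilon}\Pr[A(M(D'))=1]+\delta .$$
It is *$\varepsilon$-computationally differentially private* (CDP) [BNO08, MPRV09] if this holds with negligible $\delta$ for every polynomial-size circuit family $A$ and every sequence of polynomial-size neighbors.

A *task* is a polynomial-time utility function $u(D,y)\in\{0,1\}$. A mechanism is *$\alpha$-useful* if $\Pr[u(D,M(D))=1]\ge\alpha$ for every $D$.

Vadhan [Vad17, Open Problem 10.6] asked whether some task is solvable with CDP but not with SDP. A closely related question of Mironov, Pandey, Reingold and Vadhan [MPRV09] is whether every CDP mechanism is computationally indistinguishable from an SDP mechanism. This property is called SIM-CDP.

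### 1.2 Previous results

- Groce, Katz and Yerukhimovich [GKY11] ruled out separations for a class of low-dimensional tasks and for certain black-box constructions.
- Bun, Chen and Vadhan [BCV16] separated CDP from *efficient* SDP. Their task has an inefficient SDP mechanism.
- Ghazi, Ilango, Kamath, Kumar and Manurangsi [GIKKM23] gave what is, to our knowledge, the only separation from all SDP mechanisms. For constant $\varepsilon$, their task has a $(1-o(1))$-useful $\varepsilon$-CDP mechanism, and no $(O(1),n^{-27})$-SDP mechanism with constant usefulness.

The last result assumes non-interactive witness-indistinguishable proofs, laconic collision-resistant *keyless* hash functions, and *differing-inputs* obfuscation for public-coin samplers. Neither of the last two primitives is known to follow from standard assumptions.

### 1.3 Our result

**Assumption.** There exist subexponentially secure one-way functions and a subexponentially secure, perfectly correct indistinguishability obfuscator (iO) for circuits. Security is against non-uniform adversaries.

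Jain, Lin and Sahai [JLS21] construct such an obfuscator from the subexponential hardness of SXDH, LWE, LPN over large fields, and polynomial-stretch pseudorandom generators in $\mathsf{NC}^0$.

Throughout, $n$ is both the security parameter and the intended number of rows, and is sufficiently large.

**Theorem 1.** *Under the Assumption, for every integer $b\ge1$ there is a task $u$, with rows of $\mathrm{poly}(n)$ bits, such that:*

1. *For every polynomial-time computable $\varepsilon(n)\le1$ with $\varepsilon=\omega(\log n/n)$, there is a polynomial-time $\varepsilon$-CDP mechanism that is $1$-useful.*
2. *There is a distribution $\mathcal D$ on $n$-row databases such that every $(n^b,\delta)$-SDP mechanism $M'$, efficient or not, satisfies*
$$\Pr_{D\sim\mathcal D}[u(D,M'(D))=1]\le n\delta+2^{-n}.$$

Part 2 holds even if $M'$ is private only under replacement, or only under addition and removal.

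The theorem removes both nonstandard assumptions of [GIKKM23] and strengthens both sides of the separation. It also shows that CDP does not imply SIM-CDP under the Assumption. Section 7 proves this and shows that the parameters are essentially optimal.

Our assumption is formally incomparable with that of [GIKKM23], because we need subexponential security. Our rows are long strings, whereas their whole database is an $n$-bit string. Both tasks are built for the purpose of the separation.

### 1.4 The idea

We start from Halpern and Pass's theory of games with costly computation [HP08]. They show that utility functions and distinguishers are interchangeable: simulation fails exactly when some game pays for a view that no simulator can produce. Their analysis of the finitely repeated prisoner's dilemma has a parallel in our construction. A finite game unravels from its last round, but the unravelling stops when recognizing the last round is too costly. In other words, *a horizon that is too costly to detect behaves like no horizon*.

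A similar effect arises in our setting. We publish an obfuscated membership test for a random subtree around a secret root $x$, cut off at depth $R$. Without the cutoff, moving the root to a neighbor would barely change the distribution. The cutoff confines the subtree to a small region, and an unbounded observer can exploit this. An efficient observer cannot detect the cutoff, because reaching it requires solving a hard backward-induction puzzle (Sections 3 and 4).

The privacy loss for one tree can be made any inverse polynomial by increasing $R$. We can therefore release far more trees than there are rows (Section 5). A fingerprinting argument shows that no SDP mechanism can do the same (Section 6).

## 2. Preliminaries

### 2.1 Conventions and tools

We use three relations between distributions. Each is required to hold for every polynomial-size circuit family $A$.

- $X\approx Y$: the distinguishing advantage of $A$ is negligible.
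- $X\approx_qY$: the advantage is $O(2^{-q(n)})$. We call this *security level $q$*.
- $X\lesssim_\varepsilon Y$: $\Pr[A(X)=1]\le e^\varepsilon\Pr[A(Y)=1]+\mathrm{negl}(n)$.

All statements hold for every sequence of auxiliary choices, such as vertices and hybrid indices. Since adversaries are non-uniform, the error bounds are uniform over these choices. In particular, $2^k$ hybrid steps at level $k+n$ have negligible total error. Polynomially many $\lesssim$ steps compose by adding their parameters, provided the sum is at most 1.

The Assumption provides the following tools. For the first two, any polynomial security level is obtained by enlarging the security parameter polynomially.

**Obfuscation.** The circuit $\mathcal O(C)$ always computes the same function as $C$. If $C,C'$ have the same size and compute the same function, then $\mathcal O(C)\approx_q\mathcal O(C')$. We pad each circuit to the size of the largest circuit that replaces it in the proofs. These circuits come from a fixed finite list of polynomial-size templates.

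**Puncturable pseudorandom functions** ([GGM86, HILL99]; see [SW14]). These exist for any polynomial input and output lengths. For a key $K$ and an input $v$, a punctured key $K\{v\}$ evaluates $F_K$ everywhere except at $v$. For every fixed $v$, we have $(K\{v\},F_K(v))\approx_q(K\{v\},\text{uniform})$.

**ZAPs** ([DN00]; constructed from iO and one-way functions in [BP15]). For any NP language and polynomial statement length, there is a publicly verifiable proof system with a first message $\rho$ and a response $\pi$. Honest proofs always verify. For *every* $\rho$, proofs made with two different witnesses are computationally indistinguishable. There *exists* a first message $\rho^*$ under which no false statement has an accepting proof.

### 2.2 A graph that is locally a tree

We use Margulis's construction [Mar82]. Given $R\ge1$, let $Q=2^{4R+6}$ and $V=\mathrm{SL}_2(\mathbb Z/Q)$. Join each $v\in V$ to $vA^{\pm1}$ and $vB^{\pm1}$, where
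$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
Write $\mathrm{dist}$ for the graph distance, which may be infinite, and $\mathrm{Ball}(x,r)$ for the ball of radius $r$ around $x$.

**Lemma 2.** *Distinct reduced words in $A^{\pm1},B^{\pm1}$ of length at most $2R+2$ give distinct elements of $V$. Given $x,z\in V$, one can decide in time $\mathrm{poly}(R)$ whether $\mathrm{dist}(x,z)\le2R+2$, and if so find the unique shortest path.*

*Proof.* Let the integer matrices act on the upper half-plane by Möbius transformations. Then $A$ adds 2 to $\zeta$, and $B$ adds 2 to $1/\zeta$. Define
$$\Omega_{A^{\pm1}}=\{\pm\mathrm{Re}\,\zeta\ge1\},\qquad \Omega_{B^{\pm1}}=\{\pm\mathrm{Re}(1/\zeta)\ge1\}.$$
These four regions are disjoint, because $|\mathrm{Re}\,\zeta\cdot\mathrm{Re}(1/\zeta)|<1$. None contains $\sqrt{-1}$. Each generator $s$ maps the complement of $\Omega_{s^{-1}}$ into $\Omega_s$.

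By induction, a nonempty reduced word starting with $s$ maps $\sqrt{-1}$ into $\Omega_s$. So a reduced word can be read off from its integer matrix one letter at a time.

For words of length at most $2R+2$, the entries have absolute value at most $3^{2R+2}<Q/2$. The integer matrix is therefore determined by its residue modulo $Q$. Apply this decoding to $x^{-1}z$ for at most $2R+2$ steps, and check the result. ∎

In particular, if $\mathrm{dist}(x,z)=t\le2R+1$, then at least three of the four neighbors of $z$ are at distance $t+1$ from $x$.

### 2.3 Binomial noise

Let $\mathsf B_N$ denote a sum of $N$ independent uniform signs. The following estimate is standard (cf. [DKMMN06]).

**Lemma 3.** *Let $0<\gamma\le1$, $h\ge1$ and $N\ge400nh^2/\gamma^2$. For every integer $k$ with $|k|\le h$ and every set $W$,*
$$\Pr[\mathsf B_N\in W]\le e^\gamma\Pr[\mathsf B_N+2k\in W]+2e^{-2n}.$$

*Proof.* Let $X$ count the positive signs. By Hoeffding's inequality, $|X-N/2|\le\sqrt{nN}$ except with probability $2e^{-2n}$. Note that $h\le\sqrt{nN}\le N/20$.

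Consecutive probabilities of $X$ have ratio $(N-i)/(i+1)$. If $i$ and $i+1$ are within $2\sqrt{nN}$ of $N/2$, the logarithm of this ratio has absolute value at most $4\sqrt{nN}/(0.4N)\le\gamma/h$. Multiply at most $h$ such ratios. ∎

## 3. A backward-induction puzzle

We first show that a random point can be hidden in a program. Related statements appear in [BPW16].

**Lemma 4.** *For every polynomial $q\ge n$ there are a polynomial $\ell\ge n$ and an efficient randomized algorithm $\mathsf{Pt}$ with the following properties. For $p\in\{0,1\}^\ell$, the circuit $\mathsf{Pt}(p)$ accepts exactly $p$. The circuit $\mathsf{Pt}(\bot)$ accepts nothing. For uniform $p$, we have $\mathsf{Pt}(p)\approx_q\mathsf{Pt}(\bot)$.*

*Proof.* Choose $\ell$ so that some generator $G:\{0,1\}^\ell\to\{0,1\}^{2\ell}$ cannot be distinguished from uniform with advantage $1/2$ by circuits of size $2^{3q}$. Let $\mathsf{Pt}$ obfuscate the point function or the zero function at level $2q$.

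Suppose a polynomial-size distinguisher has advantage greater than $2^{-q}$ for infinitely many $n$. Let $\psi$ be a circuit on $\ell$ bits, within the padding bound, with at most one satisfying assignment. For uniform $r$, the circuit $\psi(\cdot\oplus r)$ computes either the zero function or a uniformly random point function.

By the security of $\mathcal O$, the distinguisher separates these two cases on $\mathcal O(\psi(\cdot\oplus r))$ with gap at least $2^{-q}/2$. With $2^{2q}\mathrm{poly}(n)$ repetitions and a threshold given as advice, we decide whether $\psi$ is satisfiable, with error at most $2^{-n}$.

Now let $y\in\{0,1\}^{2\ell}$, and add a random number of random affine equations over $\mathbb F_2$ to the condition $G(s)=y$. If the condition is satisfiable, the result has exactly one solution with probability $\Omega(1/\ell)$, by the Valiant–Vazirani lemma [VV86]. Otherwise it has none. Repeating $O(\ell)$ times decides whether $y$ is in the range of $G$, with error at most $1/10$ and size $2^{2q}\mathrm{poly}(n)\le2^{3q}$. This contradicts the choice of $G$. ∎

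Next we build a long line of labels, following Bitansky, Paneth and Rosen [BPR15]. Let $m$ be the length given by Lemma 4 at level $n$, and let $\ell$ be the length it gives at level $m+n$. Take a puncturable function $F_k$ and an obfuscator, both at level $m+n$.

Put $\sigma_i=F_k(i)\in\{0,1\}^\ell$ for $0\le i\le2^m$, and write $\sigma^*=\sigma_{2^m}$. For $0\le i<2^m$ define
$$S(i,\sigma)=\begin{cases}\sigma_{i+1}&\text{if }\sigma=\sigma_i,\\ \bot&\text{otherwise.}\end{cases}$$
The *puzzle* is $\Pi=(\mathcal O(S),\sigma_0)$, and $k$ is its *trapdoor*.

**Lemma 5.** $(\Pi,\sigma^*)\approx(\Pi,\text{uniform})$.

*Proof.* Let $\omega$ be the challenge string, which is either $\sigma^*$ or uniform. The first two steps below work in both cases. Let $S_{\alpha,\beta}$ be $S$ modified to output $\bot$ whenever $\alpha\le i<\beta$.

*Open a hole.* The circuit $S$ is equivalent to one that first runs $\mathsf{Pt}(\bot)$ on $i$ and outputs $\bot$ if that test accepts. Replace $\mathsf{Pt}(\bot)$ by $\mathsf{Pt}(\alpha)$ for a uniform $\alpha\in\{0,\dots,2^m-1\}$. The result is equivalent to $S_{\alpha,\alpha+1}$. This step costs $O(2^{-n})$.

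*Widen the hole.* Let $\alpha<\beta<2^m$. The circuit $S_{\alpha,\beta}$ uses $F_k(\beta)$ only in the equality test at $i=\beta$, because index $\beta-1$ is disabled. Neither $\sigma_0$ nor $\omega$ uses it.

Puncture $k$ at $\beta$, and implement that test by $\mathsf{Pt}(\sigma_\beta)$. Replace $\sigma_\beta$ by a uniform string, and then replace the test by $\mathsf{Pt}(\bot)$. The result is equivalent to $S_{\alpha,\beta+1}$. Each such step costs $O(2^{-m-n})$, so we reach $S_{\alpha,2^m}$ at total cost $O(2^{-n})$.

*Finish.* Neither $S_{\alpha,2^m}$ nor $\sigma_0$ uses $F_k(2^m)$. Puncturing at $2^m$ shows that the two choices of $\omega$ are now indistinguishable. ∎

Let $L=m\ell$. A Savitch-style halving turns the line into $L$ binary questions. Each answer depends only on the *earlier* guesses, but can be computed publicly once all the *later* guesses are correct.

**Lemma 6.** *There are functions $s_1,\dots,s_L:\{0,1\}^L\to\{0,1\}$, efficiently computable from the trapdoor, such that for every $g\in\{0,1\}^L$:*

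1. *$s_j(g)$ depends only on $g_1,\dots,g_{j-1}$.*
2. *If $g_i=s_i(g)$ for all $i>j$, then $s_j(g)$ is efficiently computable from $(\Pi,g,j)$.*
3. *If $g_i=s_i(g)$ for all $i$, then $\sigma^*$ is efficiently computable from $(\Pi,g)$.*

*Proof.* Split $g$ into chunks $y_1,\dots,y_m\in\{0,1\}^\ell$. Let $I_0=[0,2^m]$, and let $c_h$ be the midpoint of $I_{h-1}$. Call chunk $h$ *correct* if $y_h=\sigma_{c_h}$. Let $I_h$ be the right half of $I_{h-1}$ if chunk $h$ is correct, and the left half otherwise.

Define $(s_1(g),\dots,s_L(g))$ to be the concatenation of $\sigma_{c_1},\dots,\sigma_{c_m}$. Since $c_h$ depends only on earlier chunks, property 1 holds.

Chunk $h$ is correct exactly when $S(c_h,y_h)\ne\bot$. So from $(\Pi,g)$ we can compute every interval $I_h$ and the label of its left endpoint. Since $I_m$ has length 1, one more call to $S$ gives the label of the right endpoint of $I_m$. If all chunks after $h$ are correct, then $I_h$ has the same right endpoint as $I_m$. Taking $h=0$ proves property 3.

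For property 2, let chunk $h$ contain bit $j$, so that all later chunks are correct. If chunk $h$ is correct, then $\sigma_{c_h}=y_h$. Otherwise $c_h$ is the right endpoint of $I_h$, whose label we have just computed. ∎

## 4. Hiding the root of a finite tree

### 4.1 The construction

Fix $\varepsilon_0$ such that $1/\varepsilon_0$ is a positive integer-valued polynomial in $n$. Set
$$\gamma=\frac{\varepsilon_0}{2L},\qquad N=\frac{400n}{\gamma^2}+1,\qquad N'=\frac{400nN^2}{\gamma^2},$$
$$\theta=N'+N+1,\qquad w=2\theta+1,\qquad R=2Lw,\qquad r_j=2w(L-j)\quad(1\le j\le L).$$
Note that $N$ is odd and that $R$ is polynomial in $n$. We use the graph of Section 2.2 with this $R$.

Let $x\in V$, $a\in\mathbb Z^L$ and $H:V\to\{\pm1\}^{L\times N}$. Write $\xi^H_j(v)$ for the sum of row $j$ of $H(v)$.

> **Program $P[x,a,H]$, on input $z\in V$.**
>
> 1. Reject if $\mathrm{dist}(x,z)>R$. Otherwise let $x=v_0,\dots,v_t=z$ be the shortest path.
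> 2. For each level $j\in\{1,\dots,L\}$, define counters by $d_j(v_0)=a_j$ and
> $$d_j(v_i)=d_j(v_{i-1})+1+\xi^H_j(v_i).$$
> 3. Level $j$ *passes* if $|d_j(v_i)|\le\theta$ for all $i$ with $0\le i\le t-r_j$. Accept if all levels pass.

Thus level $j$ tests the path vertices at distance at least $r_j$ from $z$. A failure at level $j$ becomes visible only $r_j$ steps later. These nested dead ends were suggested by the decorated graphs of [GHV21].

Take a puncturable function $F_K:V\to\{\pm1\}^{L\times N}$ and an obfuscator, both at level $3R+n$.

> **Algorithm $\mathsf{Hide}(x)$.** Sample $K$ and independent $a_1,\dots,a_L\sim\mathsf B_{N'}$. Output $\mathcal O(P[x,a,F_K])$.

Counters at $x$ and its neighbors always have absolute value at most $\theta$. Hence every possible output $C$ of $\mathsf{Hide}(x)$ satisfies
$$\mathrm{Ball}(x,1)\subseteq C^{-1}(1)\subseteq\mathrm{Ball}(x,R).\tag{1}$$
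The puzzle does not appear in the construction. It is used only in the analysis.

### 4.2 The horizon is undetectable

**Lemma 7.** *Fix $x\in V$, $a\in\{-N',\dots,N'\}^L$, and a circuit $E$ within the padding bound that accepts all of $\mathrm{Ball}(x,R-1)$. Then, over the choice of $K$,*
$$\mathcal O(P[x,a,F_K])\approx\mathcal O(P[x,a,F_K]\wedge E).$$

*Proof.* Sample a puzzle $\Pi$ and its trapdoor, independently of $K$. The *depth* of a vertex is its distance from $x$. For $1\le j\le L$, *block $j$* consists of the depths $(j-1)w+1,\dots,jw$.

Each $z\in\mathrm{Ball}(x,R)$ defines a guess vector $g(z)\in\{0,1\}^L$ as follows. If the path from $x$ to $z$ contains all of block $j$, let $\Sigma_j$ be the sum of $\xi_j^{F_K}$ over the path vertices in that block. Set $g_j(z)=0$ if $\Sigma_j<0$, and $g_j(z)=1$ otherwise. If the path does not contain all of block $j$, set $g_j(z)=0$.

Define a *twisted* function $\widetilde F$. For a vertex $v$ in block $j$, obtain $\widetilde F(v)$ from $F_K(v)$ by multiplying row $j$ by $(-1)^{s_j(g(v))}$. Elsewhere let $\widetilde F=F_K$.

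By Lemma 6(1), the sign at $v$ depends on $F_K$ only through vertices of strictly smaller depth. Moreover, on the path to any $z$, every vertex of block $j$ has the same sign $(-1)^{s_j(g(z))}$.

**Step 1: twisting is undetectable.** We claim that
$$\mathcal O(P[x,a,F_K])\approx\mathcal O(P[x,a,\widetilde F]),\tag{2}$$
and that the same holds with "$\wedge E$" on both sides.

We use one hybrid per vertex, as in [CLTV15]. Order the vertices of $\mathrm{Ball}(x,R)$ by depth, breaking ties lexicographically by path. Twist them one at a time in this order. Each hybrid has a polynomial-size circuit, which contains $K$, the trapdoor and a threshold vertex.

Two consecutive hybrid functions differ at most at one vertex $v$. Every sign used in either of them belongs to a vertex no deeper than $v$, so no such sign depends on $F_K(v)$. Both functions can therefore be computed by one circuit template from the trapdoor, $K\{v\}$, and a hard-wired value at $v$.

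In one hybrid this value is $F_K(v)$. In the other it is $F_K(v)$ with one row possibly negated, according to a bit computed from the trapdoor and $K\{v\}$. After $F_K(v)$ is replaced by a uniform matrix, the two distributions are identical.

Each step thus costs $O(2^{-3R-n})$, and there are at most $5^R$ steps. This proves (2). The proof with $E$ is the same.

**Step 2: the twisted program can be evaluated without the trapdoor.** Suppose we are given $K$, $\Pi$, and an input $z$ of depth $t\le R$. Compute $g=g(z)$, which needs only $K$.

We first show:
$$\text{if } t-r_i\ge iw \text{ and level } i \text{ of } P[x,a,\widetilde F] \text{ passes, then } g_i=s_i(g).\tag{3}$$
Under these hypotheses, counter $i$ lies in $[-\theta,\theta]$ at depths $(i-1)w$ and $iw$. Its change across block $i$ therefore satisfies
$$w+(-1)^{s_i(g)}\Sigma_i\le2\theta<w.$$
So $\Sigma_i<0$ if $s_i(g)=0$, and $\Sigma_i>0$ if $s_i(g)=1$. This proves (3).

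Now evaluate the levels in the order $L,L-1,\dots,1$, rejecting at the first failure. Suppose we reach level $j$, so that all levels $i>j$ have passed. Row $j$ is twisted only in block $j$. There are two cases.

- If $t-r_j\le(j-1)w$, then level $j$ uses no twisted value, and we evaluate it from $K$.
- Otherwise $t>(2L-j-1)w$. For every $i>j$ this gives $t-r_i>(2i-j-1)w\ge iw$. By (3), $g_i=s_i(g)$ for all $i>j$. Lemma 6(2) then yields $s_j(g)$ from $\Pi$, and we can evaluate level $j$.

This procedure computes $P[x,a,\widetilde F]$ correctly on every input.

If it accepts an input of depth $t=R$, then $t-r_i=2iw\ge iw$ for all $i$. By (3), all guesses are correct, and the algorithm of Lemma 6(3) returns $\sigma^*$.

**Step 3: remove the horizon.** For $\omega\in\{0,1\}^\ell$, define a circuit $P_\omega$ as follows. It runs the procedure of Step 2 on $z$, and rejects if that procedure rejects. Otherwise it accepts if $E(z)=1$. In the remaining case, $z$ has depth $R$. The circuit then computes $\sigma^*$ by Lemma 6(3), and accepts exactly when $\sigma^*=\omega$.

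The circuit $P_\omega$ is built from $(x,a,E,K,\Pi,\omega)$ alone. If $\omega=\sigma^*$, it is equivalent to $P[x,a,\widetilde F]$. If $\omega\ne\sigma^*$, it is equivalent to $P[x,a,\widetilde F]\wedge E$.

A uniform $\omega$ equals $\sigma^*$ with probability $2^{-\ell}$. So Lemma 5 and the security of $\mathcal O$ give
$$\mathcal O(P[x,a,\widetilde F])\approx\mathcal O(P_{\sigma^*})\approx\mathcal O(P_{\mathrm{uniform}})\approx\mathcal O(P[x,a,\widetilde F]\wedge E).$$
Applying Step 1 at both ends completes the proof. ∎

### 4.3 Moving the root

**Proposition 8.** *If $x$ and $x'$ are adjacent, then $\mathsf{Hide}(x)\lesssim_{\varepsilon_0}\mathsf{Hide}(x')$.*

*Proof.* For $a,a'\in\{-\theta,\dots,\theta\}^L$, define a program $P^\circ[a,a',K]$ as follows. It rejects $z$ unless $z$ is within distance $R-1$ of $\{x,x'\}$. Otherwise, by Lemma 2, exactly one of $x,x'$ is nearer to $z$. The program runs $P[x,a,F_K](z)$ if $x$ is nearer, and $P[x',a',F_K](z)$ if $x'$ is nearer. It never evaluates $F_K$ at $x$ or at $x'$.

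Let $E$ test membership in $\mathrm{Ball}(x',R)$, which contains $\mathrm{Ball}(x,R-1)$. By Lemma 7,
$$\mathsf{Hide}(x)\approx\mathcal O(P[x,a,F_K]\wedge E).$$

Put $a'_j=a_j+1+\xi_j^{F_K}(x')$. Then $P[x,a,F_K]\wedge E$ is equivalent to $P^\circ[a,a',K]$, for three reasons.

- The set $\mathrm{Ball}(x,R)\cap\mathrm{Ball}(x',R)$ consists of the vertices within distance $R-1$ of $\{x,x'\}$.
- When $x'$ is nearer to $z$, the two programs assign the same counters along the path from $x'$ to $z$.
- Whether a path vertex is tested depends only on its distance from $z$. The only possible extra tests are at $x$, and those always pass.

Puncture $K$ at $x'$, replace $F_K(x')$ in the definition of $a'$ by a uniform matrix, and restore the full key. We obtain
$$\mathsf{Hide}(x)\approx\mathcal O(P^\circ[a,a',K]),$$
where $(a,a')$ is now independent of $K$. Its $L$ coordinate pairs are independent, and each has the law
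$$\text{(I)}\qquad a_j=\mathsf B_{N'},\qquad a'_j=a_j+1+\mathsf B_N .$$
By symmetry, the same statement holds for $\mathsf{Hide}(x')$, with the same program $P^\circ$ and the law
$$\text{(II)}\qquad a'_j=\mathsf B_{N'},\qquad a_j=a'_j+1+\mathsf B_N .$$

To compare the two laws, let $\Delta=a'_j-a_j$. Under (I), $\Delta\sim1+\mathsf B_N$, and given $\Delta$ we have $a_j\sim\mathsf B_{N'}$. Under (II), $\Delta\sim-1+\mathsf B_N$, and given $\Delta$ we have $a_j\sim\mathsf B_{N'}-\Delta$. Since $N$ is odd, $\Delta$ is even, and $|\Delta|\le2N$.

Apply Lemma 3 once to $\Delta$, with $h=1$, and once to $a_j$ given $\Delta$, with $h=N$. Over all $L$ coordinates, the multiplicative loss is $e^{2L\gamma}=e^{\varepsilon_0}$ and the additive loss is $O(Le^{-2n})$. ∎

## 5. The task and its CDP mechanism

Set
$$T=128n^4(n^b+2n),\qquad\varepsilon_0=\frac1{8Tn},$$
and take $R$, $V$ and $\mathsf{Hide}$ from Section 4.

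Call a tuple of circuits $(C_{c,e})_{1\le c\le T,\ e\in\{0,1\}}$ *well formed* if there is an $e\in\{0,1\}$ such that, for every $c$, the circuit $C_{c,e}$ is a possible output of $\mathsf{Hide}$ on some vertex. This is an NP statement: a witness consists of $e$, the vertices and the coins. Fix a ZAP for it.

Certifying a small-diameter set by a witness-indistinguishable proof follows [GIKKM23]. Placing the first ZAP message in the rows follows [BCV16].

### 5.1 The task

A *row* is a tuple $(\rho,x_1,\dots,x_T)$, where $\rho$ is a first ZAP message and each $x_c\in V$. We call $x_c$ the entry in *column* $c$.

Two rows are *compatible* if they have the same $\rho$ and their entries are at distance at most 1 in every column. A database is *coherent* if it has exactly $n$ rows and they are pairwise compatible.

If $D$ is not coherent, set $u(D,y)=1$. If $D$ is coherent, set $u(D,y)=1$ exactly when $y=((C_{c,e}),\pi)$ and both of the following hold:

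- $\pi$ is an accepting proof, under the common $\rho$, that $(C_{c,e})$ is well formed;
- for every $c$, both $C_{c,0}$ and $C_{c,1}$ accept every entry in column $c$ of $D$.

The function $u$ is computable in polynomial time.

### 5.2 Releasing one row

The algorithm $\mathsf{Rel}(\rho,x_1,\dots,x_T)$ samples $C_{c,e}\leftarrow\mathsf{Hide}(x_c)$ independently for all $c$ and $e$. It outputs these circuits together with a proof under $\rho$, made with the witness for $e=0$.

**Lemma 9.** *If rows $X,X'$ have the same $\rho$ and their entries are at distance at most 2 in every column, then $\mathsf{Rel}(X)\lesssim_{1/(2n)}\mathsf{Rel}(X')$.*

*Proof.* The proof $\pi$ does not use the coins of the circuits $C_{c,1}$. We can therefore move their roots from $X$ to $X'$ by at most $2T$ applications of Proposition 8.

Next switch to the witness for $e=1$, by witness indistinguishability. Move the roots of the circuits $C_{c,0}$ in the same way, and switch the witness back. The total loss is $4T\varepsilon_0=1/(2n)$. ∎

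### 5.3 Proof of Theorem 1(1)

The mechanism privately tests whether the database is nearly coherent, in the style of [DL09, TCKMS22], and then releases one row.

The *degree* of a row is the number of rows of $D$ compatible with it, including itself. Let $h(D)$ be the largest $h\ge0$ such that at least $h$ rows have degree at least $h$. Put
$$f(D)=\max(n,|D|)-h(D)\ge0.$$
Deleting a row lowers each of $h(D)$ and $\max(n,|D|)$ by 0 or 1. Replacing a row changes $h(D)$ by at most 1 and preserves $|D|$. So $f$ changes by at most 1 between neighbors.

Let $\eta=\varepsilon/2$ and
$$\bar p(f)=\frac1{1+e^{\eta(f-n/8)}}.$$
Define $p(0)=1$, and $p(f)=0$ for $f\ge n/4$. For the remaining $f$, let $p(f)\in[0,1]$ be a dyadic approximation of $\bar p(f)$ with error at most $2^{-n}$.

> **Mechanism $M(D)$.** With probability $p(f(D))$, output $\mathsf{Rel}(X)$, where the *pivot* $X$ is the first row of maximum degree. Otherwise output $\bot$.

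This mechanism runs in polynomial time.

**Usefulness.** If $D$ is coherent, then $f(D)=0$, so $M$ runs $\mathsf{Rel}$. Every entry is within distance 1 of the pivot's entry in the same column. By (1) and the completeness of the ZAP, $u(D,M(D))=1$ always.

**Privacy.** Let $D,D'$ be neighbors, and write $p=p(f(D))$ and $p'=p(f(D'))$.

When $f$ changes by 1, each of $\bar p(f)$ and $1-\bar p(f)$ changes by a factor of at most $e^\eta$. Also $|p(f)-\bar p(f)|\le e^{-\eta n/8}+2^{-n}$, which is negligible because $\eta n=\omega(\log n)$. Hence
$$p\le e^\eta p'+\mathrm{negl}(n),\qquad 1-p\le e^\eta(1-p')+\mathrm{negl}(n),\tag{4}$$
and the same holds with $p$ and $p'$ exchanged.

If $f(D)\ge n/4$ or $f(D')\ge n/4$, then both $p$ and $p'$ are negligible, and we are done.

Otherwise each database has more than $3n/4$ rows, and each pivot is incompatible with fewer than $n/4$ rows of its own database. The two databases share more than $3n/4-1\ge n/2$ rows. So some shared row is compatible with both pivots $X$ and $X'$.

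The pivots therefore have the same $\rho$, and their entries are at distance at most 2 in every column. Since $1/(2n)\le\varepsilon/2$, Lemma 9 gives $\mathsf{Rel}(X)\lesssim_{\varepsilon/2}\mathsf{Rel}(X')$. Together with (4), this gives, for every polynomial-size $A$,
$$\begin{aligned}\Pr[A(M(D))=1]&=(1-p)\Pr[A(\bot)=1]+p\Pr[A(\mathsf{Rel}(X))=1]\\&\le e^{\varepsilon}\Pr[A(M(D'))=1]+\mathrm{negl}(n).\end{aligned}$$
This proves Theorem 1(1). ∎

## 6. The statistical lower bound

We prove Theorem 1(2) by adapting the fingerprinting code of Boneh and Shaw [BS98]. The use of such codes for information-theoretic privacy lower bounds is due to Bun, Ullman and Vadhan [BUV14].

**The distribution $\mathcal D$.** Every row carries the sound first message $\rho^*$. Independently for each column $c$, choose a uniform directed edge $(v^0_c,v^1_c)$ of the graph and a uniform *type* $\tau_c\in\{0,\dots,n\}$. In column $c$, row $i$ holds $v^1_c$ if $i\le\tau_c$, and $v^0_c$ otherwise. The resulting database $D$ is coherent.

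**The scores.** Given an output $y$, let $\hat y_c$ be the lexicographically first vertex accepted by both $C_{c,0}$ and $C_{c,1}$. Use a fixed default vertex if there is none or if $y$ is malformed. This is the step that an efficient adversary cannot perform. Define
$$\phi_c=\mathbf 1\big[\mathrm{dist}(\hat y_c,v_c^1)<\mathrm{dist}(\hat y_c,v_c^0)\big],$$
$$Z_i=\sum_{c=1}^T\phi_c\big(\mathbf 1[\tau_c=i]-\mathbf 1[\tau_c=i-1]\big)\qquad(1\le i\le n).$$
The sum of the scores telescopes:
$$\sum_{i=1}^nZ_i=\sum_{c=1}^T\phi_c\big(\mathbf 1[\tau_c=n]-\mathbf 1[\tau_c=0]\big).\tag{5}$$

Let $M'$ be $(n^b,\delta)$-SDP, and let $y=M'(D)$.

**Claim A.** *The probability that $u(D,y)=1$ and $Z_i<T/(8n^2)$ for all $i$ is at most $2e^{-2n}$.*

*Proof.* Call a column *unanimous* if all its entries are equal, that is, if $\tau_c\in\{0,n\}$. The number $U$ of unanimous columns is binomial with mean $2T/(n+1)\ge 3T/(2n)$. By Hoeffding's inequality,
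$$\Pr[U<T/n]\le e^{-T/(2n^2)}\le e^{-2n}.$$

Condition on a pair $(D,y)$ with $U\ge T/n$ and $u(D,y)=1$. By the soundness of $\rho^*$, the circuits are well formed. By (1), the vertices accepted by both circuits of column $c$ lie in a ball of radius $R$. They include $\hat y_c$ and all entries of that column. So $\hat y_c$ is within distance $2R$ of those entries.

The output $y$ depends on the edges and types only through $D$. Under our conditioning, the hidden variables of the unanimous columns are therefore independent. In each such column, the type is equally likely to be $0$ or $n$. Given the type, the unseen endpoint is a uniform neighbor of the common entry.

By Lemma 2, the unseen endpoint is farther from $\hat y_c$ than the common entry with probability at least $3/4$. Hence
$$\Pr[\phi_c=1\mid\tau_c=n]\ge\tfrac34,\qquad\Pr[\phi_c=1\mid\tau_c=0]\le\tfrac14 .$$

So (5) is a sum of $U$ independent variables in $[-1,1]$, each of mean at least $1/4$. By Hoeffding's inequality, it is at least $U/8\ge T/(8n)$, except with probability $e^{-U/128}\le e^{-2n}$. When it is that large, some $Z_i$ is at least $T/(8n^2)$. ∎

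**Claim B.** *For each $i$, $\Pr[Z_i\ge T/(8n^2)]\le\delta+e^{-2n}$.*

*Proof.* Let $D^{(i)}$ be $D$ with row $i$ deleted or replaced by a fixed row, according to the notion of neighbor under which $M'$ is private. First suppose that $Z_i$ is computed from $M'(D^{(i)})$.

Condition on all the edges, on the set $J=\{c:\tau_c\in\{i-1,i\}\}$, and on the types outside $J$. This determines $D^{(i)}$. Condition also on the output, which then determines every $\phi_c$.

The types in $J$ remain independent and uniform in $\{i-1,i\}$. So $Z_i$ is a sum of at most $T$ independent uniform signs, and
$$\Pr[Z_i\ge T/(8n^2)]\le e^{-T/(128n^4)}=e^{-n^b-2n}.$$

For each fixed choice of edges and types, the condition $Z_i\ge T/(8n^2)$ is a test on the output. Apply differential privacy to $D$ and $D^{(i)}$, and average over the edges and types. For $y=M'(D)$, the probability is at most $e^{n^b}e^{-n^b-2n}+\delta$. ∎

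Combining the two claims gives
$$\Pr[u(D,M'(D))=1]\le n\delta+(n+2)e^{-2n}\le n\delta+2^{-n}.$$
This completes the proof of Theorem 1. ∎

## 7. Consequences and optimality

### 7.1 CDP does not imply simulation

SIM-CDP asks for a single SDP simulator that fools every efficient distinguisher on every database. In the weak form of simulation used by Halpern and Pass [HP08], the simulator may depend on both the distinguisher and the input distribution. Even this weak form fails.

**Corollary 10.** *Under the Assumption, for every $b$ and $\varepsilon$ as in Theorem 1, there are an efficient $\varepsilon$-CDP mechanism $M$, a distribution $\mathcal D$, and a polynomial-time distinguisher with the following property. For every $(n^b,\delta)$-SDP mechanism $M'$, the distinguisher tells $(D,M(D))$ from $(D,M'(D))$, for $D\sim\mathcal D$, with advantage at least $1-n\delta-2^{-n}$.*

*Proof.* Use the utility function $u$ as the distinguisher. ∎

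### 7.2 The parameters are essentially optimal

In these remarks, databases have $n$ rows and neighbors differ by replacement.

**The bound $n\delta$ is attained.** Let $\delta\le1/n$. With probability $n\delta$, apply $\mathsf{Rel}$ to a uniformly random row, and otherwise output $\bot$. This mechanism is $(0,\delta)$-SDP and $n\delta$-useful. So the best SDP usefulness for our task is $n\delta$, up to an additive $2^{-n}$, for every privacy parameter between $0$ and $n^b$.

**The condition $\varepsilon=\omega(\log n/n)$ is needed.** Suppose a $1$-useful mechanism $M$ for any task is $\varepsilon$-CDP with $\varepsilon=O(\log n/n)$. Fix a database $D_0$. Apply the privacy inequality $n$ times to the efficient test $u(D,\cdot)$. This shows that
$$\Pr[u(D,M(D_0))=1]\ge e^{-n\varepsilon}-\mathrm{negl}(n)\qquad\text{for every }D.$$
So the data-independent mechanism $M(D_0)$ is $1/\mathrm{poly}(n)$-useful, and part 2 of Theorem 1 cannot hold for that task.

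**The exponent $b$ must be fixed before the task.** Suppose a $1$-useful mechanism has outputs of $\lambda=\mathrm{poly}(n)$ bits. Replace its output by a uniform string with probability $2^{-n}$. Every string then has probability at least $2^{-\lambda-n}$. The resulting mechanism is $(\lambda+n,0)$-SDP and $(1-2^{-n})$-useful.

It remains open whether a separation can be proved without obfuscation, or for a natural statistical task.
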